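\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}{Example}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sing}{\mathrm{Sing}}
\newcommand{\reg}{\mathrm{Reg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\M}{\mathcal M}
\newcommand{\dm}{\,d\mathfrak m}

\numberwithin{equation}{section}

\title[The logarithmic obstacle problem]{On the singular set of the\\ logarithmic obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the size of the singular set for energy-minimizing solutions of $\Delta u=-\log u\,\chi_{\{u>0\}}$ in $\R^n$. Their blow-ups solve the classical obstacle problem, in which singular points may fill a hypersurface, and the best known bound for the dimension was accordingly $n-1$. We prove that the free boundary is smooth outside a closed set of Minkowski dimension at most $n-3$, and that this bound is attained for every $n\ge3$. The proof treats the logarithm as an Alt--Phillips singularity whose exponent varies with the scale. After freezing the exponent over long ranges of scales, we follow the small eigenvalues of an averaged Hessian of the solution.
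\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

We study the free boundary of non-negative minimizers of the energy-functional
\begin{equation}\label{J}
\mathcal J(v,\Omega)\coloneqq\int_\Omega \frac12|Dv|^2+F(v)\,dx,\qquad F(s)\coloneqq s(1-\log s),
\end{equation}
where $\Omega\subset\R^n$ is open. Such minimizers solve the logarithmic obstacle problem
\begin{equation}\label{PDE}
\Delta u=-\log u\,\chi_{\{u>0\}}.
\end{equation}
The reaction term is unbounded near the zero level of $u$, but it grows more slowly than any power and has no exact scaling.

Singular absorption terms arise in the theory of diffusion and reaction \cite{Aris}, and the reference model is the Alt--Phillips potential $s^\gamma$. For $0<\gamma<1$, minimizing cones in the plane are flat \cite{AP}, so dimension reduction bounds the dimension of the singular set by $n-3$. Savin and Yu \cite{SY1,SY2} described the cones for $\gamma$ close to $1$ and showed that the radial one is then minimizing in $\R^3$. The endpoint $\gamma=1$ is the classical obstacle problem \cite{C}. There the singular set can have dimension $n-1$, as the solution $x_1^2/2$ shows. Equation \eqref{PDE} lies at the border between these two regimes.

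The variational theory of \eqref{PDE} was started by de Queiroz and Shahgholian \cite{QS}, who found the optimal growth $r^2|\log r|$ at free boundary points; see \cite{KS} for two phases. Blow-ups at this rate solve the classical obstacle problem, so free boundary points are either regular or singular. Near regular points, the free boundary is $C^{1,\beta}$ by Du and Zhou \cite{DZ} and $C^\infty$ by Allen, Kriventsov and Shahgholian \cite{AKS}. The closest earlier work on singular points is that of Du, Tang and Zhou \cite{DTZ}, who obtain the same description as for $\gamma=1$: the singular strata lie in $C^{1,\log}$ manifolds of dimensions $0,1,\dots,n-1$. These results leave open whether the singular set can be as large as the regular one.

In this paper, we settle the question of its dimension. For every minimizer and every compact set $K\subset\Omega$, we prove that
\[
\overline{\dim}_{\mathrm{Mink}}\big(\sing(u)\cap K\big)\le n-3,
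\]
and we show that equality occurs in every dimension $n\ge3$ (Theorem \ref{main} and Example \ref{sharp}). We also prove that the top stratum of \cite{DTZ} is empty.

The starting point is an idea of Ara\'ujo, Sobral, Teixeira and Urbano \cite{ASTU} for potentials $s^{\gamma(x)}$; see also \cite{S}. They freeze the exponent, rescale with the corresponding homogeneity $2/(2-\gamma)$, and absorb the variation of $\gamma$ in integrable remainders of a Weiss formula. In our problem, the exponent at height $s$ is
\[
\gamma=1+\frac{sF''(s)}{F'(s)}=1-\eps,\qquad \eps=\frac1{|\log s|},
\]
so it varies with the scale instead of the position. Freezing it in the limit gives $\gamma=1$, and then dimension reduction yields nothing. We therefore freeze it at a finite scale and keep track of $\eps$. The frozen picture persists during $\eps^{-2/3}$ consecutive dyadic scales, whereas the concavity of $F$ needs only about $\eps^{-1/2}$ scales to destabilize a zero set of codimension two.

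To exploit this gap, we compare $u$ with a solution $U$ of one or two variables. Minimality bounds the mass of $\Delta(u-U)$ from below. A barrier argument shows that $\Delta(u-U)$ is essentially non-positive, and this sign forces the sum of the small eigenvalues of an averaged Hessian to increase as the scale decreases. Blow-ups of rank one are thereby excluded. Near blow-ups of rank two, it follows that at most scales $u-U$ is close to a quadratic polynomial which does not vanish on the spine. This confines the singular set to one dimension less.

Several tools are borrowed. Weiss formulas \cite{W} with a scale-dependent parameter appear in \cite{KS,DZ}, and Lemma \ref{freeze} uses the formula of Monneau \cite{M}. Tracking the quadratic part of a solution across scales is an idea of Andersson, Shahgholian and Weiss \cite{ASW}, and a logarithmic instability was used to exclude singularities of minimizers in \cite{MW}. Dimension reduction through second blow-ups is due to Figalli and Serra \cite{FS}, and the final covering argument follows Cheeger and Naber \cite{CN}.

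The paper is organized as follows. Section \ref{s2} contains the setup, the scaling and the gradient estimates. In Section \ref{s3}, we prove the monotonicity formula and the persistence of the frozen picture. The averaged Hessian and the solutions $U$ are introduced in Section \ref{s4}. Section \ref{s5} contains the estimates for $\Delta(u-U)$, which are turned into differential inequalities in Section \ref{s6}. The main theorem and its sharpness are proved in Section \ref{s7}.

\section{Preliminary results}\label{s2}

\subsection{Mathematical setup}

A non-negative $u\in H^1_{\rm loc}(\Omega)\cap L^\infty_{\rm loc}(\Omega)$ is a \emph{local minimizer} if $\mathcal J(u,B)\le\mathcal J(v,B)$ for every ball $B\Subset\Omega$ and every non-negative $v\in u+H^1_0(B)$. We fix such a $u$ and a compact subset $\mathcal K$ of the free boundary $\mathcal F(u)\coloneqq\Omega\cap\partial\{u>0\}$. We assume $n\ge3$, except in Remark \ref{plane}. Constants $c,C$ may depend on $n$, $u$ and $\mathcal K$, and every $o(1)$ is uniform over base points in $\mathcal K$.

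We use two known facts. By \cite{QS}, $u$ is of class $C^1$, solves \eqref{PDE} in the sense of distributions, and satisfies
\begin{equation}\label{nondeg}
\sup_{B_r(z)}u\ge c\,r^2|\log r|\qquad\text{for $z\in\mathcal K$ and small $r$}.
\end{equation}
By \cite{GG}, if $0\le w\le L$ minimizes $\int\frac12|Dw|^2+V(w)$ in $B_1$, then $w$ obeys interior $C^{1,\alpha}$ estimates depending only on $n$, $L$ and $\|V\|_{C^{1/2}([0,L])}$.

\subsection{Scaling}

We write small radii as $r=e^{-t}$, and a dot denotes $d/dt$. Define $\ell=\ell(t)$ and $\eps=\eps(t)$ by
\[
r^2\ell=e^{-\ell},\qquad \eps\coloneqq1/\ell .
\]
Then $2t\eps\to1$, $0<\dot\ell/\ell\le2\eps$ and $\eps^2\le-\dot\eps\le2\eps^2$. The function
\[
u_{z,t}(x)\coloneqq\frac{u(z+rx)}{r^2\ell}
\]
is a local minimizer for the potential $F_\eps(s)\coloneqq s+\eps F(s)$, and it solves
\[
\Delta u_{z,t}=f_\eps(u_{z,t})\chi_{\{u_{z,t}>0\}},\qquad f_\eps(s)\coloneqq1-\eps\log s.
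\]
Moreover,
\begin{equation}\label{beta}
\partial_tu_{z,t}=\beta u_{z,t}-x\cdot Du_{z,t},\qquad \beta\coloneqq\frac2{2-\gamma},\quad\gamma\coloneqq1-\eps .
\end{equation}

\subsection{Gradient estimates near the free boundary}

The first estimate is proved as in \cite[Section 3]{ASTU}.

\begin{lemma}\label{grad}
For $y$ in a neighborhood $\mathcal O$ of $\mathcal K$ and small $r$,
\[
\sup_{B_r(y)}u\le C\big(u(y)+r^2\ell\big)\qquad\text{and}\qquad|Du(y)|^2\le Cu(y)|\log u(y)|.
\]
\end{lemma}

\begin{proof}
We may assume $u\le1$ in all the balls involved. Let $S(r)\coloneqq\sup_{B_r(y)}u$ and $b(r)\coloneqq u(y)+r^2\ell$. We claim that $S(r/2)\le\max\{Cb(r),S(r)/8\}$. Otherwise, there is a sequence of functions $w=u(y+r\,\cdot)/S(r)$ with $S(r)/b(r)\to\infty$, so that
\[
0\le w\le1\ \text{ in }B_1,\qquad w(0)\to0,\qquad \sup_{B_{1/2}}w\ge1/8 .
\]
They are minimizers for the potentials $r^2S^{-1}(F(s)+s|\log S|)$, which tend to zero in $C^{1/2}([0,1])$ because $|\log S|\le\ell$. A subsequence converges to a harmonic function that violates the strong maximum principle.

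Since $b(r/2)\ge b(r)/4$, iterating the claim gives the first estimate. If $u(y)>0$, choose $r$ with $r^2\ell=u(y)$. Then $u_{y,t}\le C$ in $B_1$, so $|Du_{y,t}(0)|\le C$, which is the second estimate.
\end{proof}

\begin{lemma}\label{loglemma}
For $y$ near $\mathcal K$ and large $t$, the function $w=u_{y,t}$ satisfies
\[
\int_{B_1\cap\{w>0\}}\log^+(1/w)\,\Delta w\,dx\le C.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff between $B_1$ and $B_2$, and let $L_\delta\coloneqq\log^+(1/(w+\delta))$. Testing the equation with $\zeta L_\delta$ gives
\[
I\coloneqq\int\zeta L_\delta\Delta w=\int_{\{w+\delta<1\}}\zeta\frac{|Dw|^2}{w+\delta}-\int L_\delta\,Dw\cdot D\zeta .
\]
On $\{0<w<1-\delta\}$, we have $\Delta w\ge1$ and, by Lemma \ref{grad},
\[
|Dw|^2\le Cwf_\eps(w)\le C(w+\delta)(1+\eps L_\delta).
\]
Hence $I\le C+C\eps I$. We conclude by letting $\delta\to0$.
\end{proof}

In particular, $\Delta u\in L^2$ near $\mathcal K$, so $u\in H^2$ there. From now on, in the definition of $u_{z,t}$ for $z\in\mathcal K$, we multiply $u$ by a fixed cutoff supported near $\mathcal K$ and equal to $1$ in a smaller neighborhood. This does not change $u_{z,t}$ in $B_{e^{t/2}}$, and $w=u_{z,t}$ now satisfies
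\begin{equation}\label{adm}
\frac{|w(x)|}{|x|^2}+\frac{|Dw(x)|}{|x|}+\fint_{B_{|x|}}|\Delta w|\le C\big(1+|\log|x||\big)\qquad\text{in }\R^n\setminus\{0\}.
\end{equation}
For the last term, we used Lemma \ref{grad}, the divergence theorem, and $\Delta u\ge0$ near $\mathcal K$. We call \emph{admissible} any $w\in H^2_{\rm loc}(\R^n)$ satisfying \eqref{adm} for some $C$.

\section{Monotonicity formula and classification of blow-ups}\label{s3}

For $z\in\mathcal K$, consider the Weiss energy with the homogeneity frozen at time $t$,
\[
W(z,t)\coloneqq\int_{B_1}\frac12|Du_{z,t}|^2+F_\eps(u_{z,t})\,dx-\frac\beta2\int_{\partial B_1}u_{z,t}^2 .
\]

\begin{theorem}\label{weiss}
For a suitable $C$ and almost every large $t$,
\[
\frac d{dt}\big(W(z,t)+C\eps\big)\le-\int_{\partial B_1}(x\cdot Du_{z,t}-\beta u_{z,t})^2 .
\]
\end{theorem}

\begin{proof}
Differentiate using \eqref{beta} and integrate by parts. The terms containing $\partial_tu_{z,t}$ cancel in $B_1$ by the equation, and on $\partial B_1$ they give the right-hand side. The remaining terms contain $\dot\eps$ or $\dot\beta$, so they are $O(\eps^2)$. Finally, $\dot\eps\le-\eps^2$.
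\end{proof}

Let $\mathcal P$ be the set of non-negative quadratic forms $p$ with $\Delta p=1$. Recall from \cite{C,W} that a non-zero, non-negative, $2$-homogeneous solution of $\Delta u_0=\chi_{\{u_0>0\}}$ either belongs to $\mathcal P$ or is a half-space solution $\frac12((x\cdot e)^+)^2$. Its energy $\int_{B_1}(\frac12|Du_0|^2+u_0)-\int_{\partial B_1}u_0^2$ equals a dimensional constant $W_*>0$ in the first case, and $W_*/2$ in the second.

\begin{corollary}\label{class}
At each $z\in\mathcal F(u)$, the limits of $u_{z,t}$ as $t\to\infty$ are either all half-space solutions, and we write $z\in\reg(u)$, or all in $\mathcal P$, and we write $z\in\sing(u)$. The set $\sing(u)$ is relatively closed in $\Omega$. For $z\in\Sigma\coloneqq\sing(u)\cap\mathcal K$,
\[
W(z,t)\ge W_*-C\eps\qquad\text{and}\qquad\inf_{p\in\mathcal P}\|u_{z,t}-p\|_{C^1(B_1)}=o(1).
\]
\end{corollary}

\begin{proof}
If $z_j\in\mathcal K$ and $t_j\to\infty$, a subsequence of $u_{z_j,t_j}$ converges in $C^1_{\rm loc}$ to some $u_0$, and $u_0\not\equiv0$ by \eqref{nondeg}. By Lemma \ref{loglemma}, $0\le\Delta u_0\le1$, with $\Delta u_0=1$ in $\{u_0>0\}$. Thus $\Delta u_0=\chi_{\{u_0>0\}}$. If $z_j\equiv z$, Theorem \ref{weiss} shows that $u_0$ is $2$-homogeneous with energy $W(z,\infty)$. This gives the alternative and the lower bound for $W$.

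The function $W(\cdot,\infty)$ is a decreasing limit of continuous functions, so $\Sigma$ is closed. By Dini's theorem, $W(\cdot,t)\to W_*$ uniformly on $\Sigma$. Hence $u_0$ is $2$-homogeneous with energy $W_*$ whenever all the $z_j$ lie in $\Sigma$.
\end{proof}

The polynomial stays frozen over a long range of scales. Set
\[
T=T(t)\coloneqq\eps^{-2/3},
\]
and note that $\ell(s)/\ell(t)=1+o(1)$ for $|s-t|\le3T$.

\begin{lemma}\label{freeze}
For $z\in\Sigma$ and large $t$, there is $p_{z,t}\in\mathcal P$ such that
\[
\sup_{|s-t|\le2T}\|u_{z,s}-p_{z,t}\|_{C^1(B_1)}=o(1).
\]
\end{lemma}

\begin{proof}
Let $p\in\mathcal P$ be $o(1)$-close to $u_{z,t-2T}$, and put $w\coloneqq u_{z,s}-p$. By \eqref{beta} and integration by parts,
\begin{align*}
-\frac12\frac d{ds}\int_{\partial B_1}w^2&=\int_{B_1}|Dw|^2-2\int_{\partial B_1}w^2+\int_{B_1}w\Delta w+O(\eps)\\
&=2\big(W(z,s)-W_*\big)+\int_{B_1}w\Delta w+O(\eps).
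\end{align*}
Here $w\Delta w$ equals $p\ge0$ on $\{u_{z,s}=0\}$, and $-\eps w\log u_{z,s}$ elsewhere. By Lemma \ref{loglemma} and Corollary \ref{class}, the last line is at least $-C\eps$. Since $\eps T\to0$, we get $\int_{\partial B_1}w^2=o(1)$ for $|s-t|\le2T$. As each $u_{z,s}$ is $o(1)$-close to $\mathcal P$ in $C^1(B_1)$, the lemma follows.
\end{proof}

\section{The averaged Hessian and the frozen models}\label{s4}

\subsection{The averaged Hessian}

Let $\theta\coloneqq x/|x|$, $\kappa(\rho)\coloneqq\min\{\rho,1/\rho\}^{1/2}$, and $d\mathfrak m\coloneqq\kappa(|x|)|x|^{-n}dx$. For admissible $w$, define
\[
\|w\|_*\coloneqq\int\Big(\frac{|w|}{|x|^2}+\frac{|Dw|}{|x|}\Big)\dm,\qquad
\M[w]\coloneqq\frac14\int_0^\infty\Big(\fint_{B_\rho}D^2w\Big)\kappa(\rho)\frac{d\rho}\rho .
\]
We have $\M[q]=D^2q$ for quadratic forms $q$, and $|\M[w]|\le C\|w\|_*$ by the divergence theorem. We also put $\M'[w]\coloneqq\frac d{ds}\big|_{s=0}\M[e^{2s}w(e^{-s}\cdot)]$.

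\begin{lemma}\label{pot}
If $w$ is admissible, then
\begin{equation}\label{rep}
\big\|w-\tfrac12x\cdot\M[w]x\big\|_*+|\tr\M[w]|\le C\int|\Delta w|\dm .
\end{equation}
Moreover, there is a function $0\le b\le n/(n-\frac12)$ such that
\begin{equation}\label{der}
\M'[w]=\frac1{4|\partial B_1|}\int\Delta w\,\big(b(|x|)I-n\,\theta\otimes\theta\big)\dm .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the fundamental solution of $\Delta$, and let $P_j(x,y)$ be the term of degree $j$ in the Taylor expansion of $\Gamma(x-y)$ at $x=0$. Define
\[
G(x,y)\coloneqq\Gamma(x-y)-P_0-P_1-\chi_{\{|y|>1\}}P_2,\qquad \iota\coloneqq\chi_{\{|y|>|x|\}}-\chi_{\{|y|>1\}}.
\]
In every dimension $n\ge2$, we have $|P_2|+|x||D_xP_2|\le C|x|^2|y|^{-n}$ and
\begin{equation}\label{G}
|G-\iota P_2|+|x||D_xG-\iota D_xP_2|\le C\begin{cases}|x|^3|y|^{-n-1},&|y|\ge2|x|,\\ |x|\big(|y|^{1-n}+|x-y|^{1-n}\big),&|y|<2|x|.\end{cases}
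\end{equation}
Integrating in $x$ gives $\|G(\cdot,y)\|_*\le C\kappa(|y|)|y|^{-n}$. So $w_0\coloneqq\int G(\cdot,y)\Delta w(y)\,dy$ satisfies $\|w_0\|_*\le C\int|\Delta w|\dm$. The function $w-w_0$ is harmonic in $\R^n$ and has finite norm $\|\cdot\|_*$, so it is a quadratic form. Since $|\M[w_0]|\le C\|w_0\|_*$, \eqref{rep} follows.

Next, let $M(\rho)\coloneqq\fint_{B_\rho}D^2w$. If $w$ has compact support, the formula for the Newtonian potential of a ball gives
\[
M(\rho)=\frac In\fint_{B_\rho}\Delta w+\int_{\R^n\setminus B_\rho}\Delta w\,\frac{I-n\,\theta\otimes\theta}{|\partial B_1||x|^n}\,dx .
\]
Therefore $\rho M'(\rho)=n\fint_{\partial B_\rho}\Delta w\,\theta\otimes\theta-I\fint_{B_\rho}\Delta w$. This identity is local, so it holds for all admissible $w$ and almost every $\rho$. Integrating it against $-\kappa(\rho)\,d\rho/(4\rho)$ gives \eqref{der}, with
\[
b(s)=\frac{ns^n}{\kappa(s)}\int_s^\infty\kappa(\rho)\rho^{-n-1}d\rho\le\frac n{n-\frac12}.\qedhere
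\]
\end{proof}

Fix $z\in\Sigma$. Let $A(t)\coloneqq\M[u_{z,t}]$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Then $A$ is of class $C^1$, and
\begin{equation}\label{A}
\dot A=\M'[u_{z,t}]-(\dot\ell/\ell)A,\qquad A(s)=D^2p_{z,t}+o(1)\quad\text{for }|s-t|\le T,
\end{equation}
by Lemma \ref{freeze} and \eqref{adm}. In particular, $\tr A=1+o(1)$ and $\lambda_n\ge-o(1)$.

\subsection{The frozen models}

For $k\in\{1,2\}$, define
\[
a\coloneqq\sum_{j>k}\lambda_j,\qquad\nu\coloneqq\Big(\sum_{j>k}\lambda_j^2\Big)^{1/2}.
\]
Until the end of Section \ref{s5}, we consider a time $t$ at which
\begin{equation}\label{H}
\lambda_k\ge c_0\qquad\text{and}\qquad\nu\le\nu_0 .
\end{equation}
For $k=1$, we take $c_0=1/(2n)$. For $k=2$, $c_0$ will be the constant in Proposition \ref{rank}. Some statements involve a parameter $\eta\in(0,\frac12)$. It is always understood that $\nu_0$ is small depending on $c_0$ and $\eta$, and that $t$ is large depending on $\nu_0$ and $\eta$. Constants do not depend on $\nu_0$, and they depend on $\eta$ only where indicated.

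We abbreviate $u_{z,t}$ to $u$, and use coordinates $x=(x',x'')\in\R^k\times\R^{n-k}$ in which $A=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$. Let $N\coloneqq\operatorname{diag}(\lambda_{k+1},\dots,\lambda_n)$, and set
\[
p\coloneqq\tfrac12x_1^2\quad(k=1),\qquad p\coloneqq\tfrac12(\alpha_1x_1^2+\alpha_2x_2^2)\quad(k=2),
\]
where $\alpha_1+\alpha_2=1$ and $\alpha_1-\alpha_2=\lambda_1-\lambda_2$. Then $p\ge c|x'|^2$ and $|D^2p-D^2p_{z,t}|\le C\nu_0$. For $k=2$, a central role is played by the frequency $\mu$, defined by
\[
\mu^2\coloneqq\eps\fint_{\mathbb S^1}\frac1p=\frac{2\eps}{\sqrt{\alpha_1\alpha_2}}.
\]
It is comparable to $\sqrt\eps$, so $\mu T\to\infty$. Finally, let $\xi(x')\in[0,1]$ be a smooth radial function, equal to $1$ for $e^{-3T}\le|x'|\le e^{3T}$ and supported in the annulus $\mathcal A\coloneqq\{\frac12e^{-3T}\le|x'|\le2e^{3T}\}$.

\begin{lemma}\label{model}
There is an even $C^2$ function $U=U(x')$ such that
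\[
\Delta U=1-\eps\xi\log U,\qquad|U-p|+|x'||D(U-p)|\le C\eps T|x'|^2,
\]
and the $x'$-block of $\M[U-p]$ is a multiple of the identity.
\end{lemma}

\begin{proof}
Let $\psi\in C(\mathcal A)$ be even, with $|\psi|\le p/2$. Put
\[
g\coloneqq-\eps\xi\log(p+\psi)=-2\eps\xi\log|x'|+O(\eps),
\]
so that $|g|\le C\eps T$. For $k=1$, let $\tilde\psi$ solve $\tilde\psi''=g$ with $\tilde\psi(0)=\tilde\psi'(0)=0$. For $k=2$, let $\tilde\psi\coloneqq\int_{\R^2}G(\cdot,y)g(y)\,dy$, with the planar kernel $G$. In both cases,
\[
|\tilde\psi|+|x'||D\tilde\psi|\le C\eps T|x'|^2 .
\]
For $k=2$, this follows from \eqref{G} and the fact that $P_2(x',\cdot)$ has zero mean on circles, so that only the $O(\eps)$ part of $g$ contributes to $\int\iota P_2\,g$. In this case, we also subtract from $\tilde\psi$ the harmonic quadratic form in $x'$ whose Hessian is the trace-free part of the $x'$-block of $\M[\tilde\psi]$. This preserves the bound.

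Since $\eps T\to0$, the map $\psi\mapsto\tilde\psi|_{\mathcal A}$ is a compact continuous map of a closed convex set into itself. By Schauder's theorem it has a fixed point, and we take $U=p+\tilde\psi$.
\end{proof}

We fix one such $U$ for each pair $(z,t)$, and define
\[
v\coloneqq u-U,\qquad\Phi\coloneqq\int|\Delta v|\dm,\qquad m\coloneqq\nu+\Phi .
\]
We call $\Phi$ the \emph{flux}. It is bounded, by \eqref{adm}. The matrix $\M[v]$ is block diagonal, with a multiple of the identity in the $x'$-block and $N$ in the $x''$-block. Hence \eqref{rep} gives
\begin{equation}\label{q}
\|v-q\|_*\le C\Phi,\qquad\|v\|_*\le Cm,\qquad\text{where }q\coloneqq\frac12x''\cdot Nx''-\frac a{2k}|x'|^2 .
\end{equation}

For $e^{-T}\le\rho\le e^T$, write $w_\rho\coloneqq\rho^{-2}w(\rho\,\cdot)$. The following properties hold in $B_4$.

\begin{enumerate}
\item[(P1)] $|v_\rho|\le C\nu_0$, $U_\rho=(1+o(1))p$, and $x'\cdot DU_\rho\ge\frac32U_\rho$.
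\item[(P2)] $\Delta v_\rho=\eps\log(U_\rho/u_\rho)+E$ in $\{u_\rho>0\}$, and $\Delta v_\rho=-\Delta U_\rho\le-\frac12$ a.e.\ in $\{u_\rho=0\}$. Here $E\coloneqq f_\eps(\rho^2U_\rho)-\Delta U_\rho$ is non-negative, vanishes for $|x'|\ge e^{-2T}$, and satisfies $\int_{B_4}E\le e^{-T}$.
\item[(P3)] $|Du_\rho|^2\le Cu_\rho(1+\eps|\log u_\rho|)$.
\item[(P4)] $\int_{B_d(y)\cap\{u_\rho>0\}}\log^+(d^2/u_\rho)\le Cd^n$ whenever $y\in B_2$ and $e^{-T}\le d\le1$.
\end{enumerate}
The first two follow from Lemmas \ref{freeze} and \ref{model}, and the last two are Lemmas \ref{grad} and \ref{loglemma} rescaled.

Sums over $\rho$ will run over the integer powers of $4$ in $[e^{-T},e^T]$. By \eqref{adm} and \eqref{q}, for every measurable $0\le g\le|\Delta v|$,
\begin{equation}\label{sum}
\begin{gathered}
\int g\dm\le C\sum_\rho\kappa(\rho)\int_{B_{1/2}}g(\rho x)\,dx+e^{-T/3},\\
\sum_\rho\kappa(\rho)\|v_\rho\|_{L^1(B_4)}\le Cm .
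\end{gathered}
\end{equation}

\section{Flux estimates}\label{s5}

\subsection{Lower bounds}

Minimality prevents $u$ from being too close to $U$.

\begin{lemma}\label{lower}
If $k=1$, then $\Phi\ge c\eps^2$ and $\Phi\ge c\eps\sqrt\nu$. If $k=2$, then $\Phi\ge e^{-(1+\eta)\pi/\mu}$.
\end{lemma}

\begin{proof}
Let $e^{-T}\le\tau\le\frac12$, and let $0\le\psi\le\tau$ be Lipschitz and supported in $B_2$. Comparing $u$ with $u+\psi$ gives
\[
0\le\int\Big(\frac12|D\psi|^2+\int_0^{\psi}\big(f_\eps(u+s)-\Delta u\big)\,ds\Big)dx .
\]
We estimate the inner integrand by (P2), with $\rho=1$. Where $u>0$, it equals
\[
-\eps\log(1+s/u)\le-\eps\log(1+s/U)+\eps|\log(U/u)|\le-\eps\log(1+s/U)+|\Delta v|+E .
\]
Almost everywhere in $\{u=0\}$, it equals
\[
f_\eps(s)=-\eps\log(1+s/U)+|\Delta v|+E+\eps\log(1+U/s),
\]
and there $\int_0^\tau\eps\log(1+U/s)\,ds\le C\tau\le C\tau|\Delta v|$. Consequently,
\begin{equation}\label{test}
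\int\Big(\eps\int_0^\psi\log(1+s/U)\,ds-\frac12|D\psi|^2\Big)dx\le C\tau(\Phi+e^{-T}).
\end{equation}

Let $k=2$. Put $S\coloneqq(1+\eta/2)\pi/(2\mu)$ and $\tau\coloneqq\eps e^{-2S}$. With a fixed cutoff $\zeta$ in the unit ball of $\R^{n-2}$, take
\[
\psi\coloneqq\tau\,\zeta(x'')\sin\Big(\frac\pi{2S}\min\{\log^+(1/|x'|),S\}\Big).
\]
For $|x'|\ge e^{-S}$ we have $\psi\le C\eps U$, so the inner integral in \eqref{test} is $(1+o(1))\psi^2/(2p)$ there. The derivatives in $x''$ contribute at most $C\tau^2S^{-2}$. In polar coordinates, the left-hand side of \eqref{test} is therefore at least
\[
\frac{\pi S}2\,\tau^2\|\zeta\|_{L^2}^2\Big((1-o(1))\mu^2-\frac{\pi^2}{4S^2}\Big)-C\tau^2\mu^2\ge c\eta\mu\tau^2 .
\]
Thus $\Phi+e^{-T}\ge c\eta\mu\eps e^{-(1+\eta/2)\pi/\mu}$, which gives the claim.

Let $k=1$, and take $\psi=\tau\zeta$ for a cutoff $\zeta$ between $B_1$ and $B_2$. Since $U\le\tau$ for $|x_1|\le\sqrt\tau$, the left-hand side of \eqref{test} is at least $c\eps\tau^{3/2}-C\tau^2$. Choosing $\tau$ to be a small multiple of $\eps^2$ gives $\Phi\ge c\eps^2$.

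It remains to show that $\Phi\ge c\eps\sqrt\nu$. Let $c_1$ be a small constant. If $\Phi\ge c_1\nu$, we take the geometric mean with the previous bound. Otherwise, \eqref{q} and the trace inequality give
\[
\int_{\{|x''|<1\}}|v-q|(x_1,x'')\,dx''\le Cc_1\nu\qquad\text{for }|x_1|<1 .
\]
Now $|x''\cdot Nx''|\ge c\nu$ on a subset of $\{|x''|<1\}$ of measure at least $c$. Hence, if $c_1$ is small and $0<|x_1|\le c_1\sqrt\nu$, we have $|v|\ge c\nu\ge2U$ for a set of points $x''$ of measure at least $c$. Since $v\ge-U$, this forces $u\ge3U$, and so $|\Delta v|\ge\eps\log3-E$ at these points. Integration yields $\Phi+e^{-T}\ge c\eps\sqrt\nu$, and $e^{-T}\le\Phi$.
\end{proof}

\subsection{Barriers}

We now pass from integral to pointwise bounds for $v$, in three cases:
\begin{enumerate}
\item[(a)] $k=1$, \ $w=-v$, \ $Y_0=|x'|^{1/2}$, \ $h_*=\eps^2$;
\item[(b)] $k=2$, \ $w=-v$, \ $Y_0=1$, \ $h_*=e^{-3\pi/(2\mu)}$;
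\item[(c)] $k=2$, \ $w=v$, \ $Y_0=1$, \ $h_*=e^{-(1-\eta)\pi/\mu}$.
\end{enumerate}
The threshold in (b) is below the bound of Lemma \ref{lower}, while the one in (c) is slightly above it.

\begin{lemma}\label{barrier}
In each case, $h_\rho\coloneqq h_*+\sup_{B_1}(w_\rho^+/Y_0)$ satisfies
\[
\sum_\rho\kappa(\rho)h_\rho\le C(m+h_*).
\]
In case {\rm(c)}, the constant depends on $\eta$.
\end{lemma}

\begin{proof}
We claim that there is $c_*>0$ such that, for $h_*\le h\le1$,
\begin{equation}\label{claim}
w_\rho\le hY_0\ \text{ in }B_4,\quad\|v_\rho\|_{L^1(B_4)}\le c_*h\quad\Longrightarrow\quad w_\rho\le\frac h{64}Y_0\ \text{ in }B_1 .
\end{equation}
Assume this, and apply it with $h=h_*+\sup_{B_4}(w_\rho^+/Y_0)+\|v_\rho\|_{L^1(B_4)}/c_*$. This number is small when $\nu_0$ is, by (P1) and, in case (a), by $w\le U$. We obtain
\[
h_\rho\le2h_*+\tfrac14h_{4\rho}+C\|v_\rho\|_{L^1(B_4)}.
\]
Multiply by $\kappa(\rho)\le2\kappa(4\rho)$ and sum. The largest $\rho$ leaves a term of size at most $Ce^{-T/2}\le h_*$, and the lemma follows from \eqref{sum}. We now prove \eqref{claim}, dropping the subscript $\rho$. In case (c), all constants below may depend on $\eta$.

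\medskip
\emph{Step 1: the profile.} In case (a), let $Y\coloneqq Y_0$. In cases (b) and (c), let $\eta'\coloneqq1/10$ and $\eta'\coloneqq\eta/2$, respectively. Let $\omega$ be the function on $\mathbb S^1$ with zero mean that solves $\eps\omega''=\mu^2-\eps/p$. It exists by the definition of $\mu$, and $|\omega|\le C$. Let $\zeta$ be smooth, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $|x'|<1$, define
\begin{gather*}
\varphi\coloneqq\eta'+(1+\eta')\mu\log\frac1{\max\{|x'|,\eps\sqrt h\}},\\
Y\coloneqq\Big(1+\eps\,\zeta\Big(\frac{|x'|}{\sqrt h}\Big)\omega\Big(\frac{x'}{|x'|}\Big)\Big)\sin\varphi+\eps^{3/4}\log\frac2{|x'|+\sqrt h}.
\end{gather*}
Since $h\ge h_*$, we have $\eta'\le\varphi\le\pi-\eta'$ in case (b), and $\eta'\le\varphi<\pi/2$ in case (c). Moreover, $Y=(1+o(1))\sin\varphi$ and $|x'||DY|=o(1)$. Thus, in all three cases, for some $c_1\in(0,1]$,
\begin{equation}\label{Y}
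c_1Y_0\le Y\le2Y_0,\qquad-\frac Y{2n}\le x'\cdot DY\le\frac Y2 .
\end{equation}

Let us estimate $\Delta Y$ in cases (b) and (c), away from $x'=0$ and $|x'|=\eps\sqrt h$. Write $Y=Y_1+Y_2$ for the two summands. Then
\[
-\Delta Y_2=\frac{\eps^{3/4}\sqrt h}{|x'|(|x'|+\sqrt h)^2}.
\]
We have $-\Delta Y_1\ge0$ for $|x'|<\sqrt h$, and $-\Delta Y_1\ge-C\eps/h$ for $\sqrt h\le|x'|\le2\sqrt h$. For $|x'|\ge2\sqrt h$,
\[
-\Delta Y_1=\Big(\frac{(1+\eta')^2\mu^2(1+\eps\omega)-\mu^2}{|x'|^2}+\frac\eps p\Big)\sin\varphi\ge(1+c)\frac\eps p\sin\varphi .
\]
Therefore
\begin{equation}\label{LY}
\frac{-\Delta Y}Y\ge\begin{cases}(1+c)\,\eps/p&\text{if }|x'|\ge\eps^{-1/10}\sqrt h,\\[2pt] c\,\eps^{19/20}/(|x'|\sqrt h)&\text{if }|x'|\le\eps^{-1/10}\sqrt h.\end{cases}
\end{equation}

\medskip
\emph{Step 2: sliding.} Define $d_0$ by $2nd_0^2=c_1/128$. In $B_4\cap\{|x'|\ge d_0/2\}$, (P1) and (P2) give $|v|\le U/2$ and $|\Delta v|\le|v|$. By interior estimates,
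\begin{equation}\label{lat}
|v|\le Cc_*h\qquad\text{in }B_3\cap\{|x'|\ge d_0\}.
\end{equation}
For small $c_*$, this proves \eqref{claim} where $|x'|\ge d_0$. Fix $|y''|\le1$, and consider, in the cylinder $\mathcal C\coloneqq\{|x'|\le d_0,\ |x''-y''|\le1\}$, the functions
\[
\Psi_\Theta\coloneqq\frac h{c_1}\,Y(x')\big(\Theta+|x''-y''|^2-n|x'|^2\big),\qquad\Theta\ge2nd_0^2 .
\]
If $w\le\Psi_\Theta$ in $\mathcal C$ for $\Theta=2nd_0^2$, then \eqref{claim} follows by setting $x''=y''$. Otherwise, let $\Theta$ be the least value for which $w\le\Psi\coloneqq\Psi_\Theta$, and let $x$ be a contact point. In case (a), we may take $x'\ne0$, because $w\le C|x'|^2$. By the hypothesis $w\le hY_0$ and by \eqref{lat}, the point $x$ is interior to $\mathcal C$ if $c_*$ is small. At $x$, we have
\[
chY_0\le w=\Psi\le hY_0 .
\]

\medskip
\emph{Step 3: the contact point.} In cases (a) and (b), $U\ge w\ge chY_0$ at $x$. So $|x'|\ge ch^{2/3}$ and $|x'|\ge c\sqrt h$, respectively. In particular, $E=0$, $\eps|\log|x'||\le1$, and $Y$ is smooth near $x$. By (P1) and \eqref{Y},
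\[
x'\cdot Du=x'\cdot DU-x'\cdot D\Psi\ge\tfrac32U-\tfrac12\Psi\ge U .
\]
Thus $|Du|\ge c|x'|$, and (P3) gives $u\ge c|x'|^2$ at $x$.

In case (c), $u\ge w\ge ch$ at $x$. Since $\varphi<\pi/2$, the function $Y$ has concave corners at $x'=0$ and along $|x'|=\eps\sqrt h$. As $w$ is $C^1$, contact does not occur there.

In all cases, then, $w$ and $\Psi$ are $C^2$ near $x$, and $-\Delta\Psi\le-\Delta w$ at $x$. The last factor of $\Psi$ has Laplacian at most $-2$, so \eqref{Y} implies $-\Delta\Psi\ge(-\Delta Y/Y)\Psi$. By (P2), where $E\ge0$, and the inequality between the logarithmic and geometric means,
\begin{equation}\label{contact}
\frac{-\Delta Y}Y\le\frac{\eps|\log(u/U)|}{|u-U|}\le\frac\eps{\sqrt{uU}}\qquad\text{at }x .
\end{equation}
In case (a), this gives $1/(4|x'|^2)\le C\eps/|x'|^2$, which is false. In cases (b) and (c), we have $u\ge ch$, so $\sqrt{uU}\ge c|x'|\sqrt h$. If $|x'|\ge\eps^{-1/10}\sqrt h$, then also $|v|\le h=o(1)U$, so $\sqrt{uU}=(1+o(1))p$. In both ranges of $|x'|$, \eqref{contact} contradicts \eqref{LY}.
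\end{proof}

\subsection{Upper bounds}

We deduce that the positive part of $\Delta v$ is small. For $k=2$, the whole flux is small unless $m$ is close to its lower bound.

\begin{lemma}\label{upper}
Let $\Phi_+\coloneqq\int(\Delta v)^+\dm$. Then
\[
\Phi_+\le C\eps m^{2/3}\quad(k=1),\qquad\Phi_+\le C\mu m\quad(k=2).
\]
If $k=2$ and $m\ge e^{-(1-\eta)\pi/\mu}$, then $\Phi\le C_\eta\,m/|\log\nu_0|$.
\end{lemma}

\begin{proof}
Let $h=h_\rho$ be as in case (a) or (b). Put $d\coloneqq Ch^{2/3}$ or $d\coloneqq C\sqrt h$, respectively, with $C$ so large that $hY_0\le U_\rho/2$ for $|x'|\ge d$. In $B_1\cap\{|x'|\ge d\}$, (P2) gives $(\Delta v_\rho)^+\le C\eps hY_0/|x'|^2$. In $B_1\cap\{|x'|\le d\}$, it gives
\[
(\Delta v_\rho)^+\le\eps\log^+(Cd^2/u_\rho)\chi_{\{u_\rho>0\}}+E .
\]
We cover the latter set by $Cd^{k-n}$ balls of radius $d$ and use (P4). The outcome is
\begin{equation}\label{loc}
\int_{B_1}(\Delta v_\rho)^+\le e^{-T}+\begin{cases}C\eps h^{2/3}&(k=1),\\ C\eps h|\log h|\le C\mu h&(k=2).\end{cases}
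\end{equation}
By Lemma \ref{lower}, with $\eta=1/4$ when $k=2$, we have $h_*\le Cm$. The bounds for $\Phi_+$ now follow from \eqref{sum}, Lemma \ref{barrier} and, for $k=1$, H\"older's inequality.

For the last assertion, let $h$ be the sum of the numbers $h_\rho$ of cases (b) and (c), and let $d=C\sqrt h$ as before. Then $|v_\rho|\le h\le C\nu_0$ in $B_1$. In $B_1\cap\{|x'|\ge d\}$, we have $|\Delta v_\rho|\le C\eps h/|x'|^2$, whose integral is at most $C\mu h$. Take a cutoff
\[
\zeta\coloneqq\zeta_1(\log|x'|/\log d)\,\zeta_2(x''),
\]
supported in $\{|x'|\le\sqrt d,\ |x''|\le\frac34\}$ and equal to $1$ on $\{|x'|\le d,\ |x''|\le\frac12\}$. Then $\|\Delta\zeta\|_{L^1}\le C/|\log d|$, and \eqref{loc} gives
\[
\int\zeta|\Delta v_\rho|=2\int\zeta(\Delta v_\rho)^+-\int v_\rho\Delta\zeta\le C\mu h+\frac{Ch}{|\log\nu_0|}+2e^{-T}.
\]
We conclude by \eqref{sum} and Lemma \ref{barrier}, since $\mu\le1/|\log\nu_0|$ for large $t$.
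\end{proof}

\section{Evolution of the small eigenvalues}\label{s6}

The flux drives the matrix $A(t)$ in a definite direction.

\begin{lemma}\label{ode}
Near times at which \eqref{H} holds, $a$ is $C^1$ and $\nu$ is Lipschitz. At such times (almost everywhere, for $\dot\nu$),
\[
\dot a\ge c\Phi-C\Phi_+-C\eps m,\qquad|\dot\nu|\le C(\Phi+\eps\nu).
\]
\end{lemma}

\begin{proof}
There is a gap between $\lambda_k$ and $\lambda_{k+1}$. So, if $B$ is the $x''$-block of $\dot A$, then $\dot a=\tr B$ and $|\dot\nu|\le C|B|$. The $x''$-block of $\M'[U]$ vanishes, because $U$ does not depend on $x''$. By \eqref{A} and \eqref{der}, $|B|\le C(\Phi+\eps\nu)$ and
\[
\dot a=\frac1{4|\partial B_1|}\int(-\Delta v)\big(n|\theta''|^2-(n-k)b\big)\dm+O(\eps\nu).
\]
The factor $n|\theta''|^2-(n-k)b$ is bounded. In the cone $|\theta'|^2\le1/(4n)$, it is at least
\[
n-\frac14-\frac{n(n-1)}{n-\frac12}\ge\frac14 .
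\]
Outside this cone, (P1) and (P2) give $|\Delta v|\le C\eps|v|/|x|^2$ for $e^{-T}\le|x|\le e^T$. Hence the integral of $|\Delta v|\dm$ outside the cone is at most $C\eps m+e^{-T/3}$, and $e^{-T/3}\le\eps m$ by Lemma \ref{lower}.
\end{proof}

We first apply this with $k=1$.

\begin{proposition}\label{rank}
There are $c_0>0$ and $t_0$ such that $\lambda_2(t)\ge c_0$ for all $z\in\Sigma$ and $t\ge t_0$. In particular, every blow-up at a singular point has rank at least two.
\end{proposition}

\begin{proof}
Let $k=1$ and suppose that $\nu\le\nu_0$. By Lemma \ref{lower},
\[
\eps m^{2/3}\le\eps\nu^{2/3}+\eps\Phi^{2/3}\le C\big(\nu_0^{1/6}+\eps^{1/3}\big)\Phi .
\]
Fix $\nu_0$ small. For large $t$, Lemmas \ref{ode}, \ref{upper} and \ref{lower} then give
\begin{equation}\label{grow}
\dot a\ge c\Phi>0\qquad\text{and}\qquad\dot a\ge c\,\eps\sqrt{|a|}.
\end{equation}
Since $\lambda_n\ge-o(1)$, we have $a\ge-o(1)$ and $\nu\le a+o(1)$. So there is $t_1$, independent of $z$, such that \eqref{grow} holds whenever $t\ge t_1$ and $a\le\nu_0/2$.

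After time $t_1$, therefore, $a$ cannot cross the level $\nu_0/2$ downwards. While it is below this level, it vanishes at most once, and the bounded quantity $\operatorname{sgn}(a)\sqrt{|a|}$ grows at rate at least $c\eps$. Since $\int^\infty\eps\,dt=\infty$, we get $a\ge\nu_0/2$ from a time $t_0$ on, with $t_0$ independent of $z$. Thus $\lambda_2\ge\nu_0/(2n)$. The last assertion follows from \eqref{A}.
\end{proof}

From now on, $k=2$. Given $\sigma\in(0,1)$ and $\eta\in(0,\frac12)$, we fix $\nu_0$ so small that the results above apply and the constant in Lemma \ref{upper} satisfies $C_\eta/|\log\nu_0|\le\sigma/2$.

\begin{definition}
A time $t\ge t_0$ is \emph{good} for $z\in\Sigma$ if either $\nu\ge\nu_0/2$, or else $\nu<\nu_0/2$ and $\Phi\le\sigma\nu$. Otherwise it is \emph{bad}.
\end{definition}

\begin{proposition}\label{count}
There is $t_1=t_1(\sigma,\eta)$ such that, for all $z\in\Sigma$ and $t\ge t_1$, the bad times in $[t_1,t]$ lie in a set of measure at most $C\eta t/\sigma$. The constant $C$ does not depend on $\sigma$ or $\eta$.
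\end{proposition}

\begin{proof}
By Lemmas \ref{ode} and \ref{upper}, there is a constant $C_1$ such that, whenever $\nu\le\nu_0$, the function $g\coloneqq\dot a+C_1\mu\nu$ satisfies
\begin{equation}\label{g}
g\ge c(\Phi+\mu\nu),\qquad|\dot\nu|\le Cg .
\end{equation}
Let $\tau$ be a small constant, independent of $\sigma$ and $\eta$. Consider an interval $I=[t_*,t_*+\tau/\mu_*]$, where $t_*$ is large and $\mu_*\coloneqq\mu(t_*)$. It suffices to show that the bad times in $I$ lie in a set of measure at most $C\eta/(\sigma\mu_*)$.

By \eqref{A}, $\mu=(1+o(1))\mu_*$ on $I$, and the oscillation of $\nu$ on $I$ is $o(1)$. If $I$ contains a bad time, it follows that $\nu\le\nu_0$ on all of $I$.

Given $h>0$, let $s_1$ and $s_2$ be the first and last times in $I$ at which $\nu\le h$, if there are any. Put $Q\coloneqq\int_{s_1}^{s_2}g$. By \eqref{g}, $\nu\le h+CQ$ on $[s_1,s_2]$. Hence
\[
Q\le a(s_2)-a(s_1)+2C_1\tau(h+CQ)\le Ch+C\tau Q .
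\]
Fixing $\tau$ small, we obtain
\begin{equation}\label{level}
\int_{I\cap\{\nu\le h\}}g\,dt\le Ch\qquad\text{for every }h>0 .
\end{equation}

Set $h_-\coloneqq e^{-(1+2\eta)\pi/\mu_*}$ and $h_+\coloneqq e^{-(1-2\eta)\pi/\mu_*}$. By Lemma \ref{lower}, $g\ge ch_-$ on $I$. So \eqref{level} shows that $I\cap\{\nu\le h_-\}$ has measure at most $C$.

At a bad time, $g\ge c\sigma\nu$. Also $\nu\le h_+$ at such a time, since otherwise Lemma \ref{upper} would give $\Phi\le\sigma(\nu+\Phi)/2$, and so $\Phi\le\sigma\nu$. By \eqref{level}, each set
\[
I\cap\{h/2<\nu\le h\}\cap\{g\ge c\sigma\nu\}
\]
has measure at most $C/\sigma$. The range $(h_-,h_+]$ is covered by at most $C\eta/\mu_*$ intervals $(h/2,h]$, which completes the proof.
\end{proof}

\section{Free boundary regularity}\label{s7}

We return to the original meaning of $u$. At good times, singular points concentrate near a subspace of codimension three.

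\begin{lemma}\label{split}
Let $t$ be large, depending on $\sigma$ and $\eta$, and let $r=e^{-t}$. Suppose that $Z\subset\Sigma$ has diameter at most $r$, and that each $z\in Z$ has a good time $t_z\in[t-1,t]$. Then $Z$ lies within distance $C\sigma r$ of an affine subspace of dimension $n-3$.
\end{lemma}

\begin{proof}
Let $\nu_z$ be the value of $\nu$ at $(z,t_z)$. If some $\nu_z$ is at least $\nu_0/2$, call this point $z_0$. Otherwise, choose $z_0$ with $\nu_{z_0}\ge\frac12\sup_Z\nu_z$. We use the coordinates and notation of Section \ref{s4} at $(z_0,t_{z_0})$.

A point $z\in Z$ corresponds to a point $y\in\overline{B_1}$ at which $Du_{z_0,t_{z_0}}$ vanishes. By Lemma \ref{freeze} and \eqref{A}, $|Ay|=o(1)$. Proposition \ref{rank} then gives $|y_1|+|y_2|=o(1)$. If $\nu_{z_0}\ge\nu_0/2$, then $\lambda_3\ge c\nu_0$, so also $|y_3|=o(1)$, and we are done.

In the remaining case, the flux at $(z,t_z)$ is at most $\sigma\nu_z$ for every $z\in Z$. We compute the average of $Du$ over $B_r(z)$ in two ways. First, apply \eqref{q} at $(z,t_z)$. Since $U+q$ is even,
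\[
\Big|\fint_{B_r(z)}Du\Big|\le C\sigma\nu_z\,r\ell(t)\le C\sigma\nu_{z_0}\,r\ell(t).
\]
Next, apply \eqref{q} at $(z_0,t_{z_0})$, where $B_r(z)$ becomes a ball $B_d(y)$ with $1/e\le d\le1$. Since $U$ does not depend on $x''$,
\[
\fint_{B_d(y)}D_{x''}u_{z_0,t_{z_0}}=Ny''+O(\sigma\nu_{z_0}).
\]
It follows that $|Ny''|\le C\sigma\nu_{z_0}$. Here $\nu_{z_0}>0$, because the flux is positive. Fix $j\ge3$ with $|\lambda_j|\ge\nu_{z_0}/\sqrt n$. Then $|y_j|\le C\sigma$ for all points of $Z$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $n\ge3$, and let $u$ be a local minimizer of \eqref{J} in $\Omega\subset\R^n$. Then $\mathcal F(u)$ is a $C^\infty$ hypersurface outside the relatively closed set $\sing(u)$. For every compact $K\subset\Omega$, the set $\sing(u)\cap K$ has upper Minkowski dimension at most $n-3$. In particular,
\[
\dim_{\mathcal H}\sing(u)\le n-3 .
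\]
\end{theorem}

\begin{proof}
For the regular set, we use the following case of \cite[Theorem 1.2]{AKS}. Let $f\in C^1((0,1])$ be positive, with $f(1)=1$ and $-\frac14\le sf'(s)/f(s)\le0$. Let $\phi$ vanish on $(-\infty,0]$ and be the positive solution of $\phi''=f(\phi)$, $\phi(0)=\phi'(0)=0$, to the right of $0$. There is $\delta=\delta(n)>0$ such that, if $0\le w\le1$ is a minimizer in $B_1$ for the potential $\int_0^sf$ and
\[
\phi(x_n-\delta)\le w\le\phi(x_n+\delta)\qquad\text{in }B_1,
\]
then $\partial\{w>0\}$ is $C^\infty$ in $B_{1/2}$. If $z\in\reg(u)$, then, after a rotation, $u_{z,t}\to\frac12(x_n^+)^2$ locally uniformly along a sequence. By \eqref{nondeg}, these functions eventually vanish in $B_1\cap\{x_n\le-\delta/2\}$. So the result applies with $f=f_\eps$ and $w=u_{z,t}$.

For the singular set, take $\mathcal K=\mathcal F(u)\cap K$. Fix a large $H$ and let $\sigma\coloneqq e^{-H}$. Call an integer $j$ \emph{good} for $z\in\Sigma$ if Lemma \ref{split} is applicable at $t=jH$ and the interval $[jH-1,jH]$ contains a good time for $z$. By Proposition \ref{count}, among $1,\dots,J$ at most
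\[
C(\sigma,\eta)+C\eta HJ/\sigma
\]
integers fail to be good for $z$. We choose $\eta$ so that this number is at most $J/H$ for all large $J$.

Divide $\Sigma$ into at most $2^J$ classes, according to which of these integers are good. Consider a subset of one class with diameter at most $e^{-jH}$. It can always be divided into $Ce^{nH}$ sets of diameter at most $e^{-(j+1)H}$. If $j$ is good for the class, Lemma \ref{split} shows that $Ce^{(n-3)H}$ sets suffice. Here $C$ does not depend on $H$. By induction on $j$, the set $\Sigma$ is covered by
\[
C(H)\,(2C)^Je^{(n-3)HJ+3J}
\]
sets of diameter at most $e^{-JH}$. Its upper Minkowski dimension is therefore at most $n-3+(3+\log(2C))/H$, and we let $H\to\infty$.
\end{proof}

The bound cannot be improved in any dimension.

\begin{example}\label{sharp}
For every $n\ge3$, there is a local minimizer of \eqref{J} in a ball whose singular set is the intersection of that ball with a subspace of dimension $n-3$.
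\end{example}

\begin{proof}
For small $r_0$, consider the map
\[
\mathcal T\phi(r)\coloneqq-\int_0^r\frac1{s^2}\int_0^s\rho^2\log\phi(\rho)\,d\rho\,ds
\]
on the set of $\phi\in C([0,r_0])$ with $r^2\le\phi(r)\le r$. We have
\[
\tfrac16r^2|\log r|\le\mathcal T\phi(r)\le Cr^2|\log r|,
\]
and $\mathcal T$ is continuous and compact. By Schauder's theorem, it has a fixed point $\phi$, and $\phi\ge8r^2$ if $r_0$ is small.

Write $x'=(x_1,x_2,x_3)$, and let $u\coloneqq\phi(|x'|)$ in $B_{r_0}$. This function solves \eqref{PDE}. Let $u+\psi\ge0$ be a competitor in a ball $B\Subset B_{r_0}$. From $\log(1+s)\le s$, we get
\[
F(u+\psi)-F(u)+\psi\log u=\psi-(u+\psi)\log(1+\psi/u)\ge-\psi^2/u .
\]
By the equation and Hardy's inequality in $\R^3$,
\[
\mathcal J(u+\psi,B)-\mathcal J(u,B)\ge\int_B\frac12|D\psi|^2-\frac{\psi^2}{8|x'|^2}\,dx\ge0 .
\]
So $u$ is a local minimizer. Its free boundary is $\{x'=0\}\cap B_{r_0}$. The blow-ups at these points are radial in $x'$, so all of them are singular points.
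\end{proof}

\begin{remark}\label{plane}
A local minimizer in the plane remains one after adding a dummy variable, and a singular point would then produce a singular segment in $\R^3$. Thus Theorem \ref{main} also implies that $\sing(u)$ is empty for $n=2$. The proof does not show that $\mathcal H^{n-3}(\sing(u))$ is locally finite, nor that singular points are isolated when $n=3$.
\end{remark}

\end{document}
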